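\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[in]{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\sO}{\mathscr O}
\newcommand{\sI}{\mathscr I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{A short proof of the unramified Grothendieck--Serre conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Liu's theorem that the Grothendieck--Serre conjecture holds for unramified regular rings. The argument treats all reductive groups at once and needs no presentation lemma.
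\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The following conjecture goes back to remarks of Serre \cite[page~31]{Ser58} and Grothendieck \cite[pages~26--27]{Gro58}.

\begin{conj}[Grothendieck--Serre]\label{conj:gs}
Let $R$ be a regular local ring and let $G$ be a reductive $R$-group scheme. A $G$-torsor over $R$ that has a point over $\Frac R$ has a point over $R$.
\end{conj}

Liu recently established the unramified case, in the form below. Our purpose is to give a simpler proof.

\begin{theorem}[{\cite[Theorem~1.2]{Liu26}}]\label{thm:main}
Let $\OO$ be a Dedekind ring, let $R$ be a Noetherian semilocal flat $\OO$-algebra with geometrically regular fibres, and let $G$ be a reductive $R$-group scheme. Then every generically trivial $G$-torsor over $R$ is trivial. Equivalently, for all such $G$, the following map is injective:
\[
 H^1(R,G)\longrightarrow H^1(\Frac R,G).
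\]
\end{theorem}

The first form implies the second: if $E$ and $E'$ are generically isomorphic, then $\underline{\mathrm{Isom}}_G(E,E')$ is a generically trivial torsor under the reductive group $\underline{\mathrm{Aut}}_G(E)$. Taking $\OO$ to be a prime field or $\mathbb Z_{(p)}$ gives the local statement.

\begin{corollary}
Conjecture~\ref{conj:gs} holds for every regular local ring $(R,\fm)$ that contains a field or whose residue characteristic $p$ does not lie in $\fm^2$.
\end{corollary}

For applications to reductive models, product formulas and Borel subgroups, see \cite[Section~1]{Liu26}.

\subsection{History}
We list the results closest to ours; \cite{Ces22b} gives a fuller account of the older literature.
\begin{enumerate}[label={\upshape(\roman*)}]
\item Tori were treated by Colliot-Th\'el\`ene and Sansuc \cite{CTS87}, and semilocal Dedekind rings by Nisnevich \cite{Nis84} and Guo \cite{Guo22}.
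\item For rings containing a field, the conjecture is a theorem of Fedorov--Panin \cite{FP15} and Panin \cite{Pan20}. Their geometric method descends from \cite{CTO92} and \cite{PSV15}.
\item For unramified rings of mixed characteristic, work of Fedorov \cite{Fed22} was followed by proofs for quasi-split groups by \v{C}esnavi\v{c}ius \cite{Ces22a}, for groups defined over $\OO$ by Guo--Liu \cite{GL23}, and for totally isotropic groups by \v{C}esnavi\v{c}ius--Fedorov \cite{CF23}.
\item Liu \cite{Liu26}, starting from \cite{CF23}, removed all restrictions on $G$. This is the only earlier proof of Theorem~\ref{thm:main} that we know.
\end{enumerate}

\subsection{Outline of the proof}
One reduces to the case when $R$ is a semilocal ring of a smooth affine $\OO$-scheme $X$. Let $E$ be a generically trivial torsor. It is well known that $E$ is trivial once it is the restriction, along a section, of a torsor over a smooth affine $R$-curve that is trivial away from an $R$-\emph{finite} closed subscheme. A \emph{quasi-finite} subscheme is easy to obtain, and the difficulty in mixed characteristic is finiteness. We achieve it in two stages.
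\begin{enumerate}[label={\upshape(\arabic*)}]
\item As in \cite[Proposition~2.8]{CF23}, quasi-finiteness suffices to extend $E$ from the zero section to a torsor $Q$ over an open $\A^1_X\setminus B$. The missing locus $B$ lies over a hypersurface $V(f)\subset X$ that contains no component of an $\OO$-fibre of $\Spec R$. We retain one more feature of the construction: there is a \emph{monic} polynomial $h(t)$ such that $B\subset V(h)$ and $Q$ is trivial away from $V(h)$.
\item We map a smooth $R$-curve $C$ with a section $s$ to $X$ so that, on the closed fibres, $f$ has no zero outside $s$. After shrinking $C$, there is a finite map $g\colon C\to\A^1_R$ that vanishes on $s$. We restrict $Q$ to the graph $t=g^N$. For large $N$, the leading term of $h(g^N)$ dominates the others, so $V(h(g^N))$ is $R$-finite. The graph meets $B$ in a closed subset of this finite scheme with empty closed fibres, so it does not meet $B$ at all.
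\end{enumerate}
The idea of restricting the family of \cite{CF23} to the graph of a high power of a function is due to Liu. In \cite{Liu26}, the image of $B$ is first made finite by a presentation lemma, the family is modified so that it descends from $C$ to an open of the line, and the power then serves to extend a torsor across the boundary. What is new here is that the monic equation alone gives finiteness along the graph, and that this finiteness also keeps the graph away from $B$.

As a result, we do not need the presentation lemma \cite[Proposition~2.3]{CF23} or the Bertini theorems behind it. Nor do we need the reduction to simply connected groups through purity for the Brauer group, the arguments with Borel subgroups and loop groups of \cite[Sections~4--5]{Liu26}, or the Milnor patching and dilation of \cite[Section~3]{Liu26}. Beyond Popescu's theorem and foundational facts, we quote only the three theorems of Section~\ref{sec:prelim}. All three also underlie \cite{Liu26}, the first by way of \cite{CF23}. The geometry, including stage~(1), is proved in full.

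\subsection{Notation and conventions}\label{conv}
Fields count as Dedekind domains. We write $k_c$ for the residue field of a point $c$ and $\Gamma(Y)$ for the ring of functions on a scheme $Y$. The ring $R$ is always Noetherian and semilocal, and $k$ ranges over its residue fields at the maximal ideals. The \emph{closed fibres} of an $R$-scheme $Y$ are the schemes $Y_k$. A \emph{pointed curve} $(C,s)$ is a smooth affine $R$-scheme $C$ of pure relative dimension one with a section $s$. We identify $s$ with its image, an effective Cartier divisor. Two elementary facts are used repeatedly.
\begin{enumerate}[label={\upshape(\alph*)}]
\item A nonempty closed subset of a finite $R$-scheme meets a closed fibre. Thus an open that contains the closed fibres of an $R$-finite subscheme contains that subscheme.
\item Functions on two closed subschemes of an affine scheme $Y$ that agree on the schematic intersection are restrictions of a single function on $Y$.
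\end{enumerate}

\section{Preliminary results}\label{sec:prelim}

The first input is the one-dimensional case of the conjecture.

\begin{theorem}[\cite{Nis84}, {\cite[Theorem~1]{Guo22}}]\label{thm:dedekind}
Over a semilocal Dedekind domain, generically trivial torsors under reductive group schemes are trivial.
\end{theorem}

The second is purity in dimension two.

\begin{theorem}[{\cite[th\'eor\`eme~6.13]{CTS79}}]\label{thm:purity}
Let $Y$ be an integral regular Noetherian scheme of dimension $\le2$, let $G$ be a reductive $Y$-group, and let $B\subset Y$ be closed of codimension $\ge2$. Every $G$-torsor over $Y\setminus B$ extends to $Y$.
\end{theorem}

The third, due to Panin--Stavrova \cite{PS23} and \v{C}esnavi\v{c}ius--Fedorov, compares sections of the projective line.

\begin{theorem}[{\cite[Theorem~3.5]{CF23}}]\label{thm:sections}
If $G$ is a reductive group over a semilocal ring $R$, then $Q|_{0_R}\simeq Q|_{\infty_R}$ for every $G$-torsor $Q$ over $\Pj^1_R$.
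\end{theorem}

\section{Finiteness along a graph}\label{sec:graph}

The goal of this section is Proposition~\ref{prop:graph}, which is the heart of the proof and involves no torsors. We first shrink a pointed curve to make it finite over the line. The method is the classical one for contracting components of a relative curve; compare \cite[Section~6.7]{BLR90}.

\begin{lemma}\label{lem:finite-map}
For a pointed curve $(C,s)$, there are an affine open $C'\subset C$ containing $s$ and a finite $R$-morphism $g\colon C'\to\A^1_R$ with $g\circ s=0$.
\end{lemma}

\begin{proof}
Embed $C$ as an open of a projective $R$-scheme $\ov C$, and let $\sI$ be the ideal sheaf of $\ov C\setminus C$. The section $s$ is closed in $\ov C$ and lies in $C$, so it is an effective Cartier divisor on $\ov C$ near which $\sI$ is the unit ideal. Hence there are exact sequences
\[
 0\to\sI((n-1)s)\to\sI(ns)\to\sO(ns)|_s\to0.
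\]
As $s$ is affine, the maps $H^1(\ov C,\sI((n-1)s))\to H^1(\ov C,\sI(ns))$ are surjective. Since $H^1(\ov C,\sI)$ is a Noetherian $R$-module, they are bijective for large $n$. For such an $n\geq1$, a generator of $\sO(ns)|_s$, which exists because $R$ is semilocal, lifts to a section $u\in H^0(\ov C,\sI(ns))$.

The canonical section $1$ of $\sO(ns)$ vanishes exactly along $s$, where $u$ does not. Thus $g=1/u$ is a proper morphism $\ov C\to\Pj^1_R$ that sends $s$ to $0_R$. The open $C'=g^{-1}(\A^1_R)=\{u\ne0\}$ contains $s$ and lies in $C$. It is affine, being the nonvanishing locus of a section of a line bundle on the affine scheme $C$. Therefore $C'\to\A^1_R$ is proper and affine, hence finite.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $(C,s)$ be a pointed curve, let $h\in\Gamma(C)[t]$ be monic, and let $B\subset V(h)\subset\A^1_C$ be a closed subset disjoint from $0_C$. Suppose that the projection $\A^1_C\to C$ maps the closed $R$-fibres of $B$ into $s$. After replacing $C$ by an affine open neighbourhood of $s$, there is a function $j\in\Gamma(C)$ vanishing on $s$ such that
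\begin{enumerate}[label={\upshape(\roman*)}]
\item the closed subscheme $V(h(j))\subset C$ is finite over $R$;
\item the graph of $j$ in $\A^1_C$ is disjoint from $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:finite-map}, we may assume that there is a $g\in\Gamma(C)$ vanishing on $s$ such that $\Gamma(C)$ is a finite $R[v]$-module via $v\mapsto g$. Let $b$ be a column vector of generators of this module. Write $h=t^m+\sum_{i<m}a_it^i$, and choose square matrices $M_i$ over $R[v]$ with $a_ib=M_i(g)b$. Let $N\ge1$ exceed the degrees of all their entries, and put $j=g^N$. Then
\[
 h(j)\,b=M(g)\,b,\qquad\text{where}\quad M=v^{Nm}\,\mathrm{Id}+\sum_{i<m}v^{Ni}M_i.
\]
The entries of the last sum have degree $<Nm$, so $\det M\in R[v]$ is monic. Multiplying by the adjugate of $M$ shows that $\det M$ annihilates $\Gamma(C)/(h(j))$. This quotient is therefore a finite module over $R[v]/(\det M)$, which proves (i).

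The points $c\in C$ at which the graph lies in $B$ form a closed subset of $V(h(j))$. If this subset is nonempty, then by (i) it contains a point $c$ of a closed fibre. Our hypothesis gives $c\in s$, so $j$ vanishes at $c$. This contradicts $B\cap0_C=\varnothing$.
\end{proof}

\section{Monomial curves and passage to the projective line}\label{sec:curves}

This section supplies two lemmas, each of which will be applied twice. The first produces pointed curves, and the second moves torsors from a pointed curve to the projective line.

\subsection{Functions that are nonzero on the fibres}\label{setup}
Let $X$ be an integral smooth affine scheme of relative dimension $d\geq0$ over a Dedekind domain $\OO$. Let $R$ be its semilocal ring at a nonempty finite set of points, with canonical map $\iota\colon\Spec R\to X$. If $\fm\subset R$ is a maximal ideal lying over $\fq\subset\OO$, then $R_\fm/\fq R_\fm$ is a local ring of a smooth scheme over a field, hence a domain. Since $\fq R_\fm$ is principal, the prime $\fp_\fm=\ker(R\to R_\fm/\fq R_\fm)$ has height $\le1$. Put
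\[
 S=R\setminus\textstyle\bigcup_\fm\fp_\fm,\qquad A=S^{-1}R.
\]
Then $A$ is a semilocal Dedekind domain with fraction field $\Frac R$.

Because Proposition~\ref{prop:graph} constrains only the closed fibres of the image of $B$, the substitution from Nagata's proof of Noether normalization can take the place of a presentation lemma. Part~(ii) below is an easy form of the equating of group schemes in \cite{PSV15}: we do not ask for a finite cover.

\begin{lemma}\label{lem:curve}
In the setting of \S\ref{setup}, let $G$ be a reductive $X$-group and let $f\in\Gamma(X)\cap S$. There are a pointed curve $(C,s)$ over $R$ and an $\OO$-morphism $\gamma\colon C\to X$ with $\gamma\circ s=\iota$ such that
\begin{enumerate}[label={\upshape(\roman*)}]
\item on the closed fibres of $C$, the function $\gamma^*f$ has no zero outside $s$;
\item there is an isomorphism of $C$-groups $\gamma^*G\simeq(\iota^*G)_C$ that is the identity along $s$.
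\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Omega_{R/\OO}$ is generated by exact differentials. By the Chinese remainder theorem for the ideals $\fm^2$, there are thus $z_1,\dots,z_d\in R$ whose differentials form a basis of every $\Omega_{R/\OO}\otimes_Rk$. After shrinking $X$ around $\Spec R$, they define an \'etale map $X\to\A^d_\OO$.

For each $k=R/\fm$, the map $\iota$ gives a rational point of $X\otimes_\OO k$. Its completed local ring is $k[\![y_1,\dots,y_d]\!]$, where $y_i=z_i-(z_i\bmod\fm)$. This ring is faithfully flat over $R_\fm/\fq R_\fm$, so the image $F_k$ of $f$ in it is nonzero. We claim that, for large $e$,
\begin{equation}\label{eq:nagata}
 F_k(t,t^e,\dots,t^{e^{d-1}})\ne0\quad\text{in }k[\![t]\!].
\end{equation}
Indeed, let $y_1^{a_1}\cdots y_d^{a_d}$ be the monomial of $F_k$ for which $(a_d,\dots,a_1)$ is lexicographically least. If $e$ exceeds every $a_i$, then all other monomials of $F_k$ are sent to strictly higher powers of $t$. Fix an $e$ that works for all $k$, and set
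\[
 C=X\times_{\A^d_\OO}\A^1_R,\qquad\text{where $\A^1_R\to\A^d_\OO$ has coordinates }\ z_i+t^{e^{i-1}}\in R[t].
\]
Then $C$ is affine and \'etale over $\A^1_R$, with section $s=(\iota,0)$. Let $\gamma$ be the first projection. By \eqref{eq:nagata}, the function $\gamma^*f$ is nonzero in the discrete valuation ring of $C_k$ at $s_k$. Its zeros in $C_k\setminus s_k$ therefore form a closed subset of $C$ disjoint from $s$. Passing to an affine neighbourhood of $s$ that avoids these subsets gives (i).

For (ii), consider the smooth $C$-scheme $I=\underline{\mathrm{Isom}}(\gamma^*G,(\iota^*G)_C)$. It is a torsor under $\gamma^*G^{\mathrm{ad}}$ over an \'etale locally constant $C$-scheme \cite[XXIV, 1.9--1.10]{SGA3}. Since $C$ is normal and Noetherian, the connected components of the latter are finite over $C$ \cite[X, 5.14]{SGA3}, so those of $I$ are affine. The identity of $\iota^*G$ lifts $s$ to one of these components. By the lifting property of smooth algebras \cite[Tag~07M7]{SP}, this lift extends to a $C$-morphism $C'\to I$ for some affine \'etale $C'\to C$ that is an isomorphism over $s$. Replacing $C$ by $C'$ gives (ii) and preserves (i).
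\end{proof}

The second lemma is essentially known. It combines Panin's device for finite residue fields (see \cite[Lemma~6.1]{Ces22a}) with the reembedding arguments of \cite[Lemma~6.3]{Ces22a} and \cite[Section~2]{CF23}. We give one proof for the finite and the quasi-finite cases.

\begin{lemma}\label{lem:line}
Let $G$ be a reductive group over a Noetherian semilocal ring $R$, let $(C,s)$ be a pointed curve, and let $T\subset C$ be a closed subscheme with finite closed fibres. Let $P$ be a $G$-torsor over $C$ that is trivial over $C\setminus T$. There are a monic $h\in R[t]$, a closed subset $B\subset V(h)$ disjoint from $0_R$ and of codimension $\ge2$ in $\Pj^1_R$, and a $G$-torsor $Q$ over $\Pj^1_R\setminus B$ such that
\[
 Q|_{0_R}\simeq s^*P\qquad\text{and}\qquad Q\text{ is trivial over }\Pj^1_R\setminus V(h).
\]
If $T$ is finite over $R$, one can take $B=\varnothing$.
\end{lemma}

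Here $V(h)\subset\A^1_R$ is finite over $R$, so it is closed in $\Pj^1_R$.

\begin{proof}
Enlarge $T$ to the schematic union $T\cup s$. Let $\Sigma=\bigsqcup_k\Sigma_k$ be the finite set of points of its closed fibres, with the reduced structure. We may replace $C$ by an affine open containing $\Sigma$: by \S\ref{conv}(a), this retains $s$, and it retains all of $T$ if $T$ is finite. We may also pull everything back to a finite \'etale cover of $C$ to which $s$ lifts.

\smallskip
\emph{Step 1: the closed fibres.} We arrange that for each $k$ there is a map $x_k\colon C_k\to\A^1_k$ that sends $s_k$ to $0$, is \'etale along $\Sigma_k$, and restricts to a closed immersion $\Sigma_k\hookrightarrow\A^1_k\setminus\{1\}$.

Choose $n\ge3$ such that, for each finite $k$, the line $\A^1_k$ has at least $r=\#\Sigma$ closed points of every degree $\ge n-1$. For $c\in\Sigma$, choose a monic separable $F_c\in k_c[y]$ of degree $n$, divisible by $y$ if $c\in s$. When $k_c$ is finite, require moreover that $F_c/y$ be irreducible if $c\in s$, and that $F_c$ be irreducible otherwise. By \S\ref{conv}(b), the $F_c$ lift to a monic $F\in\Gamma(C)[y]$ whose constant term vanishes on $s$. Invert its discriminant, and replace $C$ by the cover $\{F=0\}$, with $s$ lifted by $y=0$.

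If $k$ is finite, the new $\Sigma_k$ consists of $s_k$ and at most $r$ other points, each of degree $\ge n-1\geq2$. So there is an injection of $\Sigma_k$ into $\A^1_k\setminus\{1\}$ that preserves degrees and sends $s_k$ to $0$. On any smooth $k$-curve, the first infinitesimal neighbourhood of a closed point $c$ is $k$-isomorphic to $\Spec k_c[\varepsilon]/(\varepsilon^2)$. Any $x_k\in\Gamma(C_k)$ that induces isomorphisms between these neighbourhoods of matched points is as required.

If $k$ is infinite, embed $C_k$ in an affine space with $s_k$ at the origin. A general linear form $x_k$ separates the finitely many geometric points of $\Sigma_k$, takes the value $1$ at none of them, and is nonzero on the tangent line of $C_k$ at each. It is then \'etale along $\Sigma_k$. Its restriction to $\Sigma_k$ is finite, unramified and radicial, hence a closed immersion.

\smallskip
\emph{Step 2: an \'etale map that embeds $T$.} The quasi-finite locus of $T$ is open, so we may shrink $C$ to make $T$ quasi-finite. By Zariski's main theorem, $T$ is then open in a finite $R$-scheme $\ov T$. Each $T_k$ is open and closed in the Artinian scheme $\ov T_k$. By \S\ref{conv}(b), there is an $\ov x\in\Gamma(\ov T)$ that equals $0$ on $s$, equals $x_k$ on each $T_k$, and equals $1$ on each $\ov T_k\setminus T_k$. Likewise, there is an $x\in\Gamma(C)$ that equals $\ov x$ on $T$ and $x_k$ on each $C_k$. By the fibrewise criterion, $x\colon C\to\A^1_R$ is \'etale along $\Sigma$, and we shrink $C$ to make it \'etale.

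For $c\in\Sigma$, the fibre of the finite map $\ov x\colon\ov T\to\A^1_R$ over $x(c)$ is $\Spec k_c=\Spec k_{x(c)}$, by Step~1. By Nakayama's lemma, $\ov x$ is therefore a closed immersion over some open $W\subset\A^1_R$ containing $x(\Sigma)$. The same description of the fibres lets us take $W$ disjoint from the closed set $\ov x(\ov T\setminus T)$. From now on $C$ need not be affine. Replace it by $x^{-1}(W)$, so that $x$ maps $T$ isomorphically onto a closed subscheme $D\subset W$. Then $T$ is a section of the \'etale map $x^{-1}(D)\to D$, so it is open in $x^{-1}(D)$. After deleting the closed set $x^{-1}(D)\setminus T$ from $C$, we have
\[
 x^{-1}(D)=T\xrightarrow{\ \sim\ }D,\qquad x\circ s=0.
\]

\emph{Step 3: patching.} Let $\ov D$ be the closure of $D$ in $\Pj^1_R$, and put $B=\ov D\setminus D=\ov D\setminus W$. Choose a monic $h\in R[t]$ with $h(\ov x)=0$, so that $\ov D\subset V(h)$. The closed set $B$ misses $0_R\subset W$. It has codimension $\ge2$, because it is nowhere dense in $\ov D$, which is nowhere dense in $\Pj^1_R$. If $T$ is finite, then so is $D$, and $B=\varnothing$.

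The \'etale map $x\colon C\to\Pj^1_R\setminus B$ is an isomorphism over the closed subscheme $D$. Nisnevich patching \cite[Theorem~A]{Ryd11} therefore glues $P$ and the trivial torsor over $\Pj^1_R\setminus\ov D$, along a trivialization over $C\setminus T$, to a torsor $Q$ over $\Pj^1_R\setminus B$ with $x^*Q\simeq P$. Pulling back along $s$ gives $Q|_{0_R}\simeq s^*P$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We fix $\OO$, $R$ and $G$ as in Theorem~\ref{thm:main}, and a $G$-torsor $E$ that is trivial over $\Frac R$.

\subsection{Reduction to a smooth base}
The ring $R$ is regular, so by passing to factors we may assume that $R$ and $\OO$ are domains. Then $E$ is trivial over $R[1/a]$ for some $a\ne0$. By Popescu's theorem \cite[Tag~07GC]{SP}, the ring $R$ is a filtered colimit of smooth $\OO$-algebras. Thus $G$, $E$, $a$ and the trivialization descend to a smooth affine $\OO$-scheme $X$. Replacing $X$ by the component that receives $\Spec R$ makes it integral, and the descended torsor is generically trivial because $a\ne0$. The map $\Spec R\to X$ factors through the semilocal ring of $X$ at the images of the closed points, and it suffices to trivialize the torsor over that ring.

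We may therefore assume that we are in the setting of \S\ref{setup}, with $G$ and $E$ defined over $X$. We must show that $E_R$ is trivial, and we are free to shrink $X$ around $\Spec R$.

\subsection{A partial family with a monic equation}\label{partial}
By Theorem~\ref{thm:dedekind}, the torsor $E$ is trivial over $A=S^{-1}R$. After shrinking $X$, it is thus trivial over $X\setminus V(f_0)$ for some $f_0\in\Gamma(X)\cap S$. Apply Lemma~\ref{lem:curve} to $f_0$ to obtain $\gamma_0\colon C_0\to X$. Then $\gamma_0^*E$ is a $G_R$-torsor over the pointed curve $C_0$ that restricts to $E_R$ along the section. It is trivial away from $V(\gamma_0^*f_0)$, whose closed fibres are finite. Lemma~\ref{lem:line} provides a monic $h\in R[t]$, a closed subset $B_0\subset V(h)$ that misses $0_R$ and has codimension $\ge2$ in $\A^1_R$, and a $G_R$-torsor $Q$ over $\A^1_R\setminus B_0$ that is trivial away from $V(h)$, with $Q|_{0_R}\simeq E_R$.

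The scheme $\A^1_A$ is regular of dimension $\le2$, so $Q_A$ extends to it by Theorem~\ref{thm:purity}. This extension and its identification with $Q$ spread out over $R[1/f]$ for some $f\in S$. Gluing extends $Q$ to $\A^1_R\setminus(B_0\cap V(f))$. Since $B_0$ misses $0_R$, some $w\in R[t]$ with $w(0)=1$ vanishes on $B_0$, and then $B_0\cap V(f)\subset V(f,h,w)$.

Restrict $Q$ to the complement of $V(f,h,w)$ and spread out. After shrinking $X$, we have $f\in\Gamma(X)\cap S$, polynomials $h,w\in\Gamma(X)[t]$ with $h$ monic and $w(0)=1$, and a $G$-torsor $Q$ over $\A^1_X\setminus B$, where $B=V(f,h,w)$, such that
\[
 Q|_{0_X}\simeq E\qquad\text{and}\qquad Q\text{ is trivial over }\A^1_X\setminus V(h).
\]

\subsection{Restriction to a graph}
Apply Lemma~\ref{lem:curve} to $f$ to obtain a pointed curve $(C,s)$ and a map $\gamma\colon C\to X$. Write $h_C\in\Gamma(C)[t]$ and $B_C\subset\A^1_C$ for the pullbacks of $h$ and $B$ along $\gamma$. The set $B_C$ lies in $V(h_C)$, and it misses $0_C$ because $w(0)=1$. It also lies over $V(\gamma^*f)$, so its closed fibres project into $s$. After shrinking $C$, Proposition~\ref{prop:graph} gives a function $j$ vanishing on $s$ such that $T=V(h_C(j))$ is $R$-finite and $(\gamma,j)$ maps $C$ into $\A^1_X\setminus B$. Put
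\[
 P=(\gamma,j)^*Q.
\]
By Lemma~\ref{lem:curve}(ii), this is a $G_R$-torsor over $C$. It is trivial over $C\setminus T$, and $s^*P\simeq E_R$ because $(\gamma,j)\circ s=(\iota,0)$.

As $T$ is finite, Lemma~\ref{lem:line} now yields a $G_R$-torsor over all of $\Pj^1_R$ that restricts to $E_R$ along $0_R$ and is trivial along $\infty_R$. By Theorem~\ref{thm:sections}, the torsor $E_R$ is trivial. This proves Theorem~\ref{thm:main}.\qed

\end{document}
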